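\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbf M}
\newcommand{\E}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[Quantitative minimality of singular subvarieties]{Quantitative minimality of singular complex subvarieties in the flat distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Inauen and Marchese showed that the area grows quadratically in the flat distance from a smooth, embedded, strictly stable submanifold. We prove a power-type growth estimate for every effective holomorphic chain in every compact K\"ahler manifold: the mass deficit of a homologous integral cycle controls a power of its flat distance from the set of minimizers. Dimension, codimension, singularities and multiplicities are arbitrary, and no nondegeneracy is assumed. The estimate follows from a quantitative form of King's characterization of analytic cycles, valid in all compact complex manifolds. For hypersurfaces of $\CP^N$ the exponent depends only on $N$. In general there is no universal exponent, even for immersed, strictly stable, uniquely minimizing surfaces.
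\end{abstract}

\maketitle

\section{Introduction}

By \L ojasiewicz's inequality, a real analytic function grows at least like a power of the distance from its set of minimum points, however singular that set is. For the area functional, White \cite{Wh} and Inauen and Marchese \cite{IM} treated the analogue of a nondegenerate minimum. In particular, \cite{IM} proves that a smooth, embedded, strictly stable submanifold $\Sigma$ satisfies
\begin{equation}\label{e:IM}
\M(S)\ge \M(\Sigma)+c\,\F(S-\Sigma)^2
\end{equation}
for all homologous integral currents $S$ in a flat neighbourhood. Here $\M$ is the mass and $\F$ the flat norm. The proof reduces to competitors which are graphs over $\Sigma$.

Mass minimizers, however, have singularities and multiplicities, and then no such reduction is available. The basic examples in higher codimension are the \emph{effective holomorphic chains} of a K\"ahler manifold: finite sums of compact complex subvarieties of a given dimension, with positive integer coefficients. Our main result covers all of them.

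\begin{theorem}\label{t:main}
Let $X$ be a compact K\"ahler manifold and $\Sigma$ an effective holomorphic chain in $X$. Let $\cC_\Sigma$ be the set of effective holomorphic chains homologous to $\Sigma$, that is, the set of mass minimizers in its integral homology class. There exist $c>0$ and $\gamma\ge2$ such that
\begin{equation}\label{e:main}
\M(S)\ge\M(\Sigma)+c\,\min\Big\{1,\inf_{T\in\cC_\Sigma}\F(S-T)\Big\}^{\gamma}
\end{equation}
for every integral cycle $S$ homologous to $\Sigma$.
\end{theorem}

The metric is only assumed to be smooth. We deduce the theorem from a statement which does not involve the K\"ahler condition. Let $X$ be a Hermitian manifold with fundamental form $\omega$, put $\Omega=\omega^k/k!$, and define the \emph{deficit} of an integral $2k$-cycle by
\[
\E(S):=\M(S)-S(\Omega).
\]
Wirtinger's inequality gives $\E(S)\ge0$. By King's theorem \cite{Ki}, equality holds exactly for effective holomorphic chains.

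\begin{theorem}\label{t:king}
Let $X$ be a compact complex manifold with a Hermitian metric, and let $M>0$. There exist $C,\alpha>0$ such that, for every integral $2k$-cycle $S$ with $\M(S)\le M$, there is an effective holomorphic chain $T$ (possibly zero) with
\[
\F(S-T)\le C\,\E(S)^{\alpha}.
\]
\end{theorem}

The last result concerns the exponent. Its second part shows that \eqref{e:IM} can fail as soon as $\Sigma$ has one singular point.

\begin{theorem}\label{t:exp}
{\rm(i)} If $X=\CP^N$ with the Fubini--Study metric and $k=N-1$, then $\alpha$ and $\gamma$ can be chosen to depend only on $N$.

{\rm(ii)} For every $q\ge2$ there are a compact K\"ahler surface and a union $\Sigma$ of $q$ smooth, strictly stable complex curves in it, meeting pairwise transversally at one common point, such that $\cC_\Sigma=\{\Sigma\}$ and \eqref{e:main} fails in every flat neighbourhood of $\Sigma$ whenever $\gamma<2q/3$.
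\end{theorem}

\subsection{Idea of the proof of Theorem \ref{t:king}}
We take cycles $S_i$ with $\E(S_i)\to0$ which converge to a holomorphic chain with support $Y$. A penalization, as in \cite{CL,IM}, provides density bounds. No further regularity of $S_i$ is used.

In each chart of a finite cover of $Y$ we find Weierstrass polynomials which vanish on $\spt S_i$ up to a power of the deficit. Their coefficients lie in an infinite dimensional space, where \L ojasiewicz's inequality is not available. The main step shows that they are approximate fixed points of a holomorphic map with compact differential, and hence lie near a finite dimensional analytic family. This map is constructed from data at regular points of $Y$ only. The singular set causes no difficulty because, once a point is removed from each component, $Y$ has neighbourhoods without Dolbeault cohomology in degree $k$.

Finally, subanalytic geometry gives a member of the family with a very small sublevel set which contains $\spt S_i$ and whose homology comes from its zero set. Thus $S_i$ is homologous, inside a very thin set, to a holomorphic chain. We check that this chain is effective and estimate the flat distance by a deformation argument.

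\subsection{Comparison with earlier work}
For smooth minimizers, quadratic estimates are proved in \cite{DM,IM}. Chodosh, Engelstein and Spolaor \cite{CES} combined the selection principle of \cite{CL} with the \L ojasiewicz--Simon inequality to treat smooth, degenerate isoperimetric regions in analytic metrics. The estimates for singular minimizers that we know of concern hypersurfaces: Lawson cones \cite{DM,Li} and, recently, all minimizing hypercones \cite{Ni}. They rest on subcalibrations or foliations on the two sides of the cone. For the Dirichlet energy, Rupflin \cite{Ru} obtained sharp estimates near rational maps of $S^2$ of any degree. We are not aware of a published estimate allowing arbitrary complex singularities and multiplicities.

Several of our tools are classical. Polynomials built from slices appear in \cite{Ki,HS}. Traces of holomorphic forms, and the reduction to finite dimensions by a compact restriction map, come from Barlet's construction of the cycle space \cite{Ba}; here they are applied to currents which are not holomorphic. The proof of Theorem \ref{t:exp}(i) follows the H\"ormander--Bombieri method \cite{Ho,Bo}.

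\section{Notation and preliminaries}

Throughout, $N=\dim_\C X$ and $n=2k$. We assume $1\le k\le N-1$, the other cases being trivial. A \emph{cycle} is an integral $n$-current without boundary, and $\cC$ is the set of effective holomorphic chains of complex dimension $k$, including $0$. We fix a real analytic embedding $X\subset\R^m$. It is bi-Lipschitz.

\subsection{Currents}
We use the compactness, constancy and slicing theorems of \cite{Fe}, and the fact that integral currents compute the singular homology of open subsets of $X$. As in \cite{IM}, $\F(Z)$ is the infimum of $\M(Z')+\M(R)$ over integral currents in $X$ with $Z=Z'+\partial R$. A cycle of sufficiently small flat norm is a boundary \cite[\S3]{IM}.

Let $S$ be a cycle with $\M(S)\le M$, and let $\xi(x)$ be a Borel choice of a positively oriented complex $k$-plane nearest to $\vec S(x)$. The number $\langle\Omega,\vec S\rangle$ is the product of the cosines of the K\"ahler angles of $\vec S$, so $|\vec S-\xi|^2\le C(1-\langle\Omega,\vec S\rangle)$. By the Cauchy--Schwarz inequality,
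\begin{equation}\label{e:tilt}
\int|\vec S-\xi|\,d\|S\|\le C\,\E(S)^{1/2}.
\end{equation}
Forms of bidegree other than $(k,k)$ vanish on $\xi$. If $\theta$ is a $C^1$ form of bidegree $(k,k-1)$ defined near $\spt S$, then $S(d\theta)=0$, and hence
\begin{equation}\label{e:dbar}
|S(\db\theta)|=|S(\partial\theta)|\le C\,\E(S)^{1/2}\|\theta\|_{C^1}.
\end{equation}

\subsection{Subanalytic sets}
\emph{Definable} means globally subanalytic. This class contains the restrictions of analytic functions to compact subanalytic sets, and is closed under first order definitions. We need the following facts; see \cite{DMi} for the general theory.
\begin{itemize}
\item[(D1)] A positive definable function of $\tau\in(0,1)$ is larger than $\tau^p$ for some $p>0$ and all small $\tau$.
\item[(D2)] A continuous definable map is topologically trivial over each piece of a finite definable partition of its target (Hardt's theorem).
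\item[(D3)] A compact definable set has a triangulation compatible with finitely many given definable subsets. It can be chosen $C^1$, hence Lipschitz, on each closed simplex \cite{OS,CP}.
\item[(D4)] In a bounded definable family of sets of dimension at most $e$, each member is covered by $Cr^{-e}$ balls of radius $r$, for every $r\le1$, with $C$ independent of the member \cite[Chapter 5]{YC}.
\end{itemize}

\subsection{Cohomology in top degree}\label{s:top}
Let $A$ be a closed analytic subset of pure dimension $k$ of a complex manifold, with no compact irreducible component. Then $A$ is strongly $k$-complete \cite{Oh}, so it has a strongly $k$-complete open neighbourhood $V$ \cite{De}. By \cite{AG}, coherent sheaves on $V$ have no cohomology in degree $k$. In particular, \emph{every smooth $\db$-closed $(k,k)$-form on $V$ is $\db$-exact}.

\subsection{Thin fillings}
The following variant of the Federer--Fleming deformation needs no bound on the mass of the filling.

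\begin{lemma}\label{l:thin}
Let $Z=\partial R$ be a cycle, where $R$ is a normal current in $X$ whose support is covered by $Lr^{-n}$ balls of radius $r\le1$. Then $\F(Z)\le C(X,L)\,\M(Z)\,r^{1/(n+1)}$.
\end{lemma}

\begin{proof}
Put $s=C_1r^{1/(n+1)}$, with $C_1$ large depending on $X$ and $L$. We may assume that $s$ is small, since $\F\le\M$. Translate the cubical grid of side $s$ in $\R^m$ by a uniformly random vector, and let $\Gamma$ be the $(m-n-1)$-skeleton of the dual grid. There is a retraction $\psi$ of $\R^m\setminus\Gamma$ onto the $n$-skeleton with $|\psi(x)-x|\le Cs$ and local Lipschitz constant at most $Cs/\dist(x,\Gamma)$; see \cite[\S29]{Si}.

For each $x$, the event $\dist(x,\Gamma)\le\rho$ has probability at most $C(\rho/s)^{n+1}$. Hence $\Gamma$ meets $\spt R$ with probability at most $CLr/s^{n+1}<1/2$. Also, the expectation of $\int(1+s/\dist(x,\Gamma))^n\,d\|Z\|$ is at most $C\M(Z)$. Choose a translation for which $\Gamma\cap\spt R=\emptyset$ and this integral is at most $2C\M(Z)$.

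The normal $(n+1)$-current $\psi_\sharp R$ is supported in the $n$-skeleton, so it vanishes. Thus $\psi_\sharp Z=0$. The affine homotopy between $\psi$ and the identity gives an integral filling of $Z$ of mass at most $Cs\M(Z)$, within distance $Cs$ of $X$. Project it to $X$.
\end{proof}

\section{Proof of Theorem \ref{t:king}: Approximate equations}

\subsection{A penalized problem}
We first replace a given cycle by one with density bounds.

\begin{lemma}\label{l:select}
Let $S$ be a cycle with $\M(S)\le M$ and $\E(S)\le1$. There is a cycle $S'$ with $\E(S')+\F(S'-S)\le\E(S)$, $\M(S')\le M+C(X)$, and
\begin{equation}\label{e:density}
c_0r^n\le\|S'\|(B_r(x))\le C r^n\qquad(x\in\spt S',\ r\le1).
\end{equation}
Here $c_0>0$ depends only on $X$, and $C$ depends only on $X$ and $M$.
\end{lemma}

\begin{proof}
Minimize $\E(S')+\F(S'-S)$ among cycles. If this quantity is at most $\E(S)$, then $\M(S')=\E(S')+S'(\Omega)\le M+C(X)$. A minimizer therefore exists, by compactness and lower semicontinuity. Comparison with $S'+\partial R$ gives
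\[
\M(S')\le\M(S'+\partial R)+(1+\sup|d\Omega|)\,\M(R).
\]
Take for $R$ the current swept out by $S'$ under the flow of a vector field. It follows that the generalized mean curvature of $S'$ is bounded by $1+\sup|d\Omega|$. The monotonicity formula \cite[\S17]{Si} gives \eqref{e:density}.
\end{proof}

Theorem \ref{t:king} is trivial when $\E(S)\ge1$, so it suffices to prove it for cycles satisfying \eqref{e:density}. Suppose it fails. Then there are such cycles $S_i$, of bounded mass, with
\begin{equation}\label{e:contra}
\inf_{T\in\cC}\F(S_i-T)>i\,E_i^{1/i},\qquad E_i:=\E(S_i).
\end{equation}
The left side is bounded, so $E_i\to0$. Also $E_i>0$, by King's theorem. Along a subsequence, $S_i\to S_\infty$ in the flat norm. Lower semicontinuity gives $\E(S_\infty)=0$, so $S_\infty\in\cC$. Since $\M(S_i)=S_i(\Omega)+E_i\to\M(S_\infty)$, the measures $\|S_i\|$ converge to $\|S_\infty\|$. By \eqref{e:density}, every neighbourhood of $Y:=\spt S_\infty$ contains $\spt S_i$ for large $i$. In particular $Y\neq\emptyset$.

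Call a sequence of numbers \emph{negligible} if it is $O(E_i^\alpha)$ for some $\alpha>0$. The symbol $\eps_i$ denotes a negligible sequence, which may change from line to line. To contradict \eqref{e:contra}, we will show that its left side is negligible. From now on $i$ is large.

\subsection{Adapted charts}
Let $\Delta_r\subset\C^k$ and $D_r\subset\C^{N-k}$ be the open polydiscs of radius $r$. A holomorphic chart $z=(y,w)$, centred at a point of $Y$ and defined near $\bar\Delta_4\times\bar D_1$, is \emph{adapted} if $Y$ does not meet $\bar\Delta_4\times\partial D_1$. Every point of $Y$ is the centre of arbitrarily small adapted charts. We write $\pi(z)=y$. When working in a chart, we restrict all currents to $\Delta_4\times D_1$. Put $\kappa=c_k\,d\bar y_1\wedge\dots\wedge d\bar y_k$, where $c_k$ is chosen so that $dy\wedge\kappa$ is the Lebesgue volume form.

The supports of the $S_i$ stay away from $\Delta_4\times\partial D_1$. By the constancy theorem, almost every slice $\langle S_i,\pi,y\rangle$ has total multiplicity $Q$, where $Q\ge1$ is the degree of $S_\infty$ over $\Delta_4$. Let $\mathcal B_i$ be the set of $y$ whose slice contains a point of negative multiplicity. Since $\langle dy\wedge\kappa,\xi\rangle\ge0$, the area formula and \eqref{e:tilt} give
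\begin{equation}\label{e:bad}
|\mathcal B_i|\le CE_i^{1/2}.
\end{equation}
For $f\in C^1$, the function $y\mapsto\langle S_i,\pi,y\rangle(f)$ has $BV$ norm at most $C\|f\|_{C^1}$. This follows by applying $\partial S_i=0$ to $f\pi^*\eta$, where $\eta$ is a compactly supported $(n-1)$-form on $\Delta_4$.

\begin{lemma}\label{l:trace}
Let $\sigma$ be a holomorphic $k$-form near the closure of an adapted chart. There are holomorphic functions $a_i^\sigma$ on $\Delta_3$ such that
\begin{equation}\label{e:trace}
\Big|S_i(\psi(y)\,\sigma\wedge\kappa)-\int a_i^\sigma\psi\Big|\le\eps_i\|\psi\|_{C^1}\qquad\text{for all }\psi\in C^1_c(\Delta_3).
\end{equation}
They converge locally uniformly to the function $a_\infty^\sigma$ which represents the distribution $\psi\mapsto S_\infty(\psi\sigma\wedge\kappa)$. If $\sigma=f\,dy$, then $\langle S_i,\pi,\cdot\rangle(f)-a_i^\sigma$ has negligible norm in $L^1(\Delta_3)$.
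\end{lemma}

\begin{proof}
The distribution $u(\psi)=S_i(\psi\sigma\wedge\kappa)$ is a measure of bounded mass. Apply \eqref{e:dbar} to the form $\psi\sigma\wedge\kappa$ with the factor $d\bar y_h$ omitted. This gives $|u(\partial\psi/\partial\bar y_h)|\le CE_i^{1/2}\|\psi\|_{C^1}$.

Let $u_t$ be the mollification of $u$ at scale $t=E_i^{1/(2n+4)}$. Then $|\db u_t|\le CE_i^{1/2}t^{-n-1}=Ct$ on $\Delta_3$. By the $L^2$ estimate for $\db$ on a polydisc \cite{Ho}, there is a holomorphic $a_i^\sigma$ with $\|u_t-a_i^\sigma\|_{L^2(\Delta_3)}\le Ct$. Since $|(u-u_t)(\psi)|\le Ct\|\psi\|_{C^1}$, we obtain \eqref{e:trace}. The convergence follows by taking for $\psi$ the translates of a radial bump function. If $\sigma=f\,dy$, then $u=\langle S_i,\pi,\cdot\rangle(f)$ is bounded in $BV$, so $\|u-u_t\|_{L^1(\Delta_3)}\le Ct$.
\end{proof}

For $1\le l\le N-k$, let $P_{i,l}(y,\cdot)$ be the monic polynomial of degree $Q$ whose roots have $h$-th power sum $a_i^{w_l^h dy}(y)$, for $h=1,\dots,Q$. By Newton's identities, its coefficients are holomorphic and locally bounded on $\Delta_3$, uniformly in $i$.

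\begin{lemma}\label{l:equations}
The supremum of $|P_{i,l}(y,w_l)|$ on $\spt S_i\cap(\Delta_2\times D_1)$ is negligible.
\end{lemma}

\begin{proof}
Write $P=P_{i,l}(y,w_l)$. For a $(k,0)$-form $\sigma$ put $|\sigma|_\xi^2=\langle c_k\,\sigma\wedge\bar\sigma,\xi\rangle$. This is a positive semidefinite Hermitian form, and $\sum_{|I|=k}|dz_I|^2_\xi\ge c>0$. We claim that
\begin{equation}\label{e:induct}
\int\psi(y)\,|P|^2\,|dz_I|_\xi^2\,d\|S_i\|\quad\text{is negligible}
\end{equation}
for every nonnegative $\psi\in C_c^\infty(\Delta_3)$ and every $I$. We use induction on the number of differentials $dw$ in $dz_I$.

Suppose first that $dz_I=dy$. By \eqref{e:tilt}, it suffices to estimate $\int g$, where $g(y)=\langle S_i,\pi,y\rangle(\psi|P|^2)$. For almost every $y\notin\mathcal B_i$ the slice consists of $Q$ points, counted with multiplicity. Compare $P_{i,l}(y,\cdot)$ with the monic polynomial whose roots are their $w_l$-coordinates. This gives
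\[
0\le g(y)\le C\sum_{h=1}^Q\big|\langle S_i,\pi,y\rangle(w_l^h)-a_i^{w_l^hdy}(y)\big|,
\]
and the right side has negligible integral. Moreover $g$ is bounded in $BV$, hence in $L^{n/(n-1)}$. Thus $\int_{\mathcal B_i}|g|\le C|\mathcal B_i|^{1/n}$, which is negligible by \eqref{e:bad}.

Now let $dz_I=\pm dw_e\wedge dz_J$, and let $G$ be either $P$ or $w_eP$. Apply $\partial S_i=0$ to $\psi\,\bar G\,dG\wedge dz_J\wedge d\bar z_J$ and use \eqref{e:tilt}:
\[
\int\psi\,|dG\wedge dz_J|^2_\xi\,d\|S_i\|\le C\int|P|\,|\partial\psi\wedge dz_J|_\xi\,d\|S_i\|+CE_i^{1/2}.
\]
The form $\partial\psi\wedge dz_J$ contains fewer differentials $dw$ than $dz_I$. So the right side is negligible, by the Cauchy--Schwarz inequality and the inductive hypothesis for a larger cutoff. Since $P\,dw_e=d(w_eP)-w_e\,dP$, this proves \eqref{e:induct}.

Take $\psi=1$ on $\Delta_{5/2}$ and sum over $I$. We find that $\int\psi|P|^2\,d\|S_i\|$ is negligible. Suppose that $|P(x)|=\eta$ at a point $x\in\spt S_i\cap(\Delta_2\times D_1)$. Then $|P|\ge\eta/2$ on $B_{c\eta}(x)$, so the integral is at least $c\eta^{n+2}$ by \eqref{e:density}.
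\end{proof}

\section{Proof of Theorem \ref{t:king}: Reduction to finite dimensions}

On each irreducible component of $Y$ choose a regular point of $Y$. Choose adapted charts centred at these points, with disjoint closures, in which $Y=\{w=0\}$. We call them \emph{special}. Complete them to a finite family of adapted charts, indexed by $j$, such that the sets $U_j=\Delta_1\times D_1$ cover $Y$. Let $Q_j$ be the degree in chart $j$.

Consider all pairs $(j,\sigma)$, where $\sigma=w^\beta dz_I$ in chart $j$, $|I|=k$ and $0\le\beta_l\le Q_j$. Let $H$ be the Banach space of tuples $a=(a^{j,\sigma})$ of bounded holomorphic functions on $\Delta_2$. Lemma \ref{l:trace} gives elements $a_i\to a_\infty$ of $H$. For any $a\in H$, let $P_{j,l}(a;y,\cdot)$ be the monic polynomial of degree $Q_j$ with power sums $a^{j,w_l^hdy}(y)$. For $a=a_i$ these are the polynomials of Lemma \ref{l:equations}.

\begin{proposition}\label{p:finite}
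There are a closed ball $B$ in a finite dimensional complex vector space, a holomorphic map $b\mapsto a(b)\in H$ defined near $B$, and points $b_i\in B$ such that $\|a_i-a(b_i)\|_H$ is negligible.
\end{proposition}

In each chart fix $\chi_j(w)\in C_c^\infty(D_1)$ which equals $1$ near the part of $Y$ in the closed chart. Let $W$ be the complement of the union of the compact sets $\bar\Delta_3\times\spt d\chi_j$. It is an open neighbourhood of $Y$. Let $\mathcal Z$ be the space of smooth $(k,k)$-forms on $X$ which are $\db$-closed on $W$. Since $\db\psi(y)\wedge\kappa=0$, we have
\begin{equation}\label{e:inZ}
\chi_j(w)\,\psi(y)\,\sigma\wedge\kappa\in\mathcal Z\qquad\text{for }\psi\in C_c^\infty(\Delta_3).
\end{equation}
The next lemma moves every form in $\mathcal Z$ into the special charts.

\begin{lemma}\label{l:move}
There are $r\in(0,1/2)$, an integer $s$, a constant $C$ and an open neighbourhood $W'$ of $Y$ such that every $\phi\in\mathcal Z$ can be written on $W'$ as
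\[
\phi=\db\theta+\sum_{j\ \mathrm{special}}\ \sum_{|I|=k}g_{j,I}\,dz_I\wedge\kappa .
\]
Here $g_{j,I}$ is smooth on $\Delta_2\times D_r$, is holomorphic in $w$, vanishes for $y\notin\bar\Delta_{1/2}$, and is extended by zero to $W'$. Moreover $\|\theta\|_{C^1}+\sum\|g_{j,I}\|_{C^1}\le C\|\phi\|_{C^s(X)}$.
\end{lemma}

\begin{proof}
Remove the centres of the special charts from $Y$ and from $W$. By \S\ref{s:top}, what remains of $Y$ has an open neighbourhood $V\subset W$ on which closed $(k,k)$-forms are $\db$-exact. Choose an open set $V'\Subset V$ which contains the part of $Y$ outside the special sets $\Delta_{1/4}\times D_1$. By the open mapping theorem for Fr\'echet spaces, there are $s$ and $C$ such that $\phi=\db\theta_0$ on $V$ with $\|\theta_0\|_{C^{k+3}(V')}\le C\|\phi\|_{C^s(X)}$.

Choose $r$ so that, in each special chart, $\bar\Delta_2\times\bar D_{2r}\subset W$ and $(\bar\Delta_2\setminus\Delta_{1/4})\times\bar D_{2r}\subset V'$. Let $\varrho(y)$ be smooth, equal to $0$ near $\bar\Delta_{1/4}$ and to $1$ outside $\Delta_{1/2}$. The form $\phi'=\phi-\db(\varrho\theta_0)$ on $\Delta_2\times D_{2r}$ is $\db$-closed and vanishes for $y\notin\bar\Delta_{1/2}$.

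Consider the part of $\phi'$ of highest degree in $d\bar w$. It is $\db_w$-closed. If that degree is positive, the Dolbeault lemma, with $y$ as a parameter, writes it as $\db_w\eta$ on a slightly smaller polydisc. Subtracting $\db\eta$ from $\phi'$ lowers the degree. The form $\eta$ is given by Cauchy integrals in $w$, so this step costs at most one derivative and does not enlarge the support in $y$. After at most $k$ steps,
\[
\phi'=\db\theta_1+\sum_Ig_{j,I}\,dz_I\wedge\kappa\qquad\text{on }\Delta_2\times D_r .
\]
The last sum is $\db$-closed, so its coefficients are holomorphic in $w$.

Let $W'$ be obtained from $V'$ by removing the special sets $\bar\Delta_1\times\bar D_1$ and then adding the special sets $\Delta_2\times D_r$. Put $\theta=\varrho\theta_0+\theta_1$ on the latter sets, and $\theta=\theta_0$ elsewhere.
\end{proof}

\begin{lemma}\label{l:recover}
There is a ball $\mathcal U\subset H$ centred at $a_\infty$ with the following property. For every $\phi\in\mathcal Z$ there is a holomorphic function $L_\phi:\mathcal U\to\C$ such that
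\[
\sup_{\mathcal U}|L_\phi|\le C\|\phi\|_{C^s},\qquad|S_i(\phi)-L_\phi(a_i)|\le\eps_i\|\phi\|_{C^s}.
\]
The constant $C$ and the sequence $\eps_i$ do not depend on $\phi$.
\end{lemma}

\begin{proof}
We have $\spt S_i\subset W'$. By Lemma \ref{l:move} and \eqref{e:dbar}, it suffices to treat one term $g\,dz_I\wedge\kappa$ in a special chart $j$. There $P_{j,l}(a_\infty;y,t)=t^{Q_j}$. Choose $\mathcal U$ so small that the roots of $P_l:=P_{j,l}(a;y,\cdot)$ lie in $\{|t|<r/4\}$ for all $a\in\mathcal U$ and $y\in\Delta_2$. Consider Hermite's interpolation polynomial
\[
\tilde g(y,w)=\int g(y,t)\prod_l\Big(1-\frac{P_l(w_l)}{P_l(t_l)}\Big)\frac{dt_l}{2\pi\sqrt{-1}\,(t_l-w_l)}=\sum_{\beta_l<Q_j}c_\beta(a;y)\,w^\beta,
\]
where the integral is over the torus $|t_l|=3r/4$. The coefficients $c_\beta$ depend holomorphically on $a$. They are supported in $\bar\Delta_{1/2}$ and satisfy $\|c_\beta(a;\cdot)\|_{C^1}\le C\|g\|_{C^1}$. Cauchy's formula for $g$ gives
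\[
|g-\tilde g|\le C\|g\|_{C^0}\sum_l|P_l(w_l)|\qquad\text{on }\Delta_2\times D_{r/2}.
\]
For $a=a_i$, Lemma \ref{l:equations} bounds the right side on $\spt S_i$ by $\eps_i\|g\|_{C^0}$. By \eqref{e:trace}, the function
\[
a\longmapsto\sum_\beta\int c_\beta(a;y)\,a^{j,w^\beta dz_I}(y)
\]
therefore has the required properties for this term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:finite}]
Let $\vartheta(y)$ be a smooth function of $|y_1|,\dots,|y_k|$ with integral $1$ and compact support in $\{5/2<|y_h|<3\text{ for all }h\}$. If $f$ is holomorphic on $\Delta_3$, then $\int f\vartheta y^{-\mu}$ is its Taylor coefficient of multi-index $\mu$. By \eqref{e:inZ}, the forms $\phi(j,\sigma,\mu)=\chi_j\vartheta y^{-\mu}\sigma\wedge\kappa$ belong to $\mathcal Z$. Their $C^s$ norms are at most $C(1+|\mu|)^s(2/5)^{|\mu|}$. Define $\mathcal K:\mathcal U\to H$ by
\[
\mathcal K(a)^{j,\sigma}(y)=\sum_\mu L_{\phi(j,\sigma,\mu)}(a)\,y^\mu .
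\]
The series converges uniformly on $\mathcal U\times\Delta_{9/4}$. Thus $\mathcal K$ is holomorphic, and its differential is compact by Montel's theorem. Comparing Taylor coefficients by means of \eqref{e:trace} and Lemma \ref{l:recover}, we get
\[
\|a_i-\mathcal K(a_i)\|_H\le\eps_i\sum_\mu(1+|\mu|)^s(4/5)^{|\mu|},
\]
which is negligible. In particular $\mathcal K(a_\infty)=a_\infty$.

The operator $\mathrm{Id}-D\mathcal K(a_\infty)$ is Fredholm. Let $\Pi_0$ and $\Pi_1$ be bounded projections onto its kernel and its range. By the inverse function theorem,
\[
\Psi(a)=\big(\Pi_0(a-a_\infty),\ \Pi_1(a-\mathcal K(a))\big)
\]
maps a neighbourhood of $a_\infty$ biholomorphically onto a neighbourhood of $0$ in the product of the kernel and the range. Let $B$ be a small closed ball in the kernel. Put $a(b)=\Psi^{-1}(b,0)$ and $b_i=\Pi_0(a_i-a_\infty)$. Then $\|a_i-a(b_i)\|_H\le C\|a_i-\mathcal K(a_i)\|_H$.
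\end{proof}

\section{Proof of Theorems \ref{t:king} and \ref{t:main}: Conclusion}

\subsection{A subanalytic family of neighbourhoods}
Choose $r_1<1$ and an open neighbourhood $O\subset\bigcup U_j$ of $Y$ which meets each $U_j$ only inside $\Delta_1\times D_{r_1}$. Let $K\subset O$ be a compact definable neighbourhood of $Y$. In chart $j$, let $\vartheta_j\ge0$ be a continuous definable function with compact support in $\Delta_2\times D_1$, equal to $1$ on $\Delta_1\times D_{r_1}$. The function
\[
\Phi(b,x)=\dist(x,K)+\sum_{j,l}\vartheta_j(x)\,\big|P_{j,l}(a(b);y,w_l)\big|,
\]
with the distance taken in $\R^m$, is continuous and definable on $B\times X$. By Lemma \ref{l:equations} and Proposition \ref{p:finite},
\begin{equation}\label{e:eta}
\eta_i:=E_i+\sup_{\spt S_i}\Phi(b_i,\cdot)\quad\text{is negligible}.
\end{equation}
Put $Z(b)=\{\Phi(b,\cdot)=0\}$, $O(b,t)=\{\Phi(b,\cdot)<t\}$, $Q=\max Q_j$, and
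\[
A_j(b)=\{(y,w)\in\Delta_1\times\C^{N-k}:P_{j,l}(a(b);y,w_l)=0\text{ for all }l\}.
\]
The analytic set $A_j(b)$ has pure complex dimension $k$. Each of its irreducible components is a branched cover of $\Delta_1$.

Fix $\tau_0\in(0,1)$ such that $O(b,\tau_0)\subset O$ for all $b$. If $t\le\tau_0$ and $(y,w)\in O(b,t)\cap U_j$, then $|P_{j,l}(a(b);y,w_l)|<t$. Hence
\begin{equation}\label{e:near}
\text{each $w_l$ is at distance less than $t^{1/Q}$ from a root of $P_{j,l}(a(b);y,\cdot)$.}
\end{equation}

\begin{lemma}\label{l:safe}
There are $\rho_0>0$ and a definable function $t_0:B\to(0,\tau_0]$, not necessarily continuous, such that the following hold for $0<t\le t_0(b)$.
\begin{itemize}
\item[(a)] Every cycle supported in $O(b,t)$ is homologous in $O(b,t)$ to a cycle supported in $Z(b)$.
\item[(b)] For each $j$ there is a ball of radius $\rho_0$ in $\Delta_1$ on which, for every $l$, distinct roots of $P_{j,l}(a(b);y,\cdot)$ are more than $2t^{1/Q}$ apart.
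\end{itemize}
\end{lemma}

\begin{proof}
Apply (D2) to $(b,x)\mapsto(b,\Phi(b,x))$. We obtain a definable function $t_1(b)>0$ such that $\Phi(b,\cdot)$ is trivial over $(0,t_1(b))$. For $0<t'<t\le t_1(b)$, the set $O(b,t)$ can then be deformed within itself into $O(b,t')$. By (D3), $Z(b)$ is a deformation retract of a neighbourhood contained in $O(b,t)$. This neighbourhood contains $O(b,t')$ for small $t'$. So $H_n(Z(b);\mathbb Z)\to H_n(O(b,t);\mathbb Z)$ is onto. By (D3) again, every class in $Z(b)$ has a Lipschitz representative, which is an integral current. This proves (a).

Consider the set of $y\in\Delta_1$ where, for some $l$, the number of distinct roots is less than its maximum. It is a proper analytic subset, and these subsets form a definable family. By (D4), its $2\rho$-neighbourhood has measure at most $C\rho^2$, uniformly in $b$. Hence it misses a closed ball in $\Delta_1$ of some fixed radius $\rho_0$. On that ball the distinct roots have a positive minimal distance. Thus the supremum $t_2(b)$ of the $t\le1$ satisfying (b) is positive, and it is definable. Take $t_0=\min\{\tau_0,t_1,t_2/2\}$.
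\end{proof}

The number $t_0(b_i)$ may be much smaller than $\eta_i$. We deal with this by changing the parameter.

\begin{lemma}\label{l:lebesgue}
There is $p>0$ such that, for every small $\tau>0$ and every $b\in B$, there is $b'\in B$ with
\[
\{\Phi(b,\cdot)\le\tau^p\}\subset O\big(b',\min\{\tau,t_0(b')\}\big).
\]
\end{lemma}

\begin{proof}
Let $\delta(\tau)$ be the supremum of those $\delta\in[0,1]$ for which the statement holds for every $b$, with $\delta$ in place of $\tau^p$. This function is definable. By (D1), it suffices to show that it is positive.

If $\delta(\tau)=0$, there are $b_\nu\in B$ and $\delta_\nu\to0$ for which no $b'$ works. Pass to a subsequence and let $b'=\lim b_\nu$. Since $\Phi(b_\nu,\cdot)\to\Phi(b',\cdot)$ uniformly, this $b'$ works for large $\nu$, a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:king}}
Put $\tau_i=\eta_i^{1/p}$. By \eqref{e:eta} and Lemma \ref{l:lebesgue}, we have $\spt S_i\subset O(b',t)$ for some $b'\in B$ and $t=\min\{\tau_i,t_0(b')\}$. By Lemma \ref{l:safe}(a), there are integral currents $T_i$ and $R_i$ with
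\[
S_i-T_i=\partial R_i,\qquad\spt T_i\subset Z(b'),\qquad\spt R_i\subset O(b',t).
\]
In $U_j$ the cycle $T_i$ is supported in $A_j(b')$. By the constancy theorem, it equals $\sum m_A[A]$ there, where $A$ runs over the irreducible components of $A_j(b')$ and $m_A\in\mathbb Z$.

We claim that $0\le m_A\le Q$. By \eqref{e:bad}, the ball of Lemma \ref{l:safe}(b) has larger measure than $\mathcal B_i$. Choose $y$ in this ball and outside $\mathcal B_i$. Discarding a null set, we may assume that $A_j(b')$ is smooth and unramified over $y$, and that
\[
\langle S_i,\pi,y\rangle-\langle T_i,\pi,y\rangle=\partial\langle R_i,\pi,y\rangle .
\]
By \eqref{e:near}, the three slices are supported in the open polydiscs of radius $t^{1/Q}$ centred at the points of $A_j(b')\cap\pi^{-1}(y)$. These polydiscs are pairwise disjoint. So the multiplicity of $\langle T_i,\pi,y\rangle$ at each centre equals the total multiplicity of $\langle S_i,\pi,y\rangle$ in the corresponding polydisc. The latter lies between $0$ and $Q_j$, because $y\notin\mathcal B_i$. Every component $A$ meets the fibre, and the claim follows.

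Thus $T_i\in\cC$, and $\M(T_i)\le C$ by (D4). By \eqref{e:near} and (D4), $\spt R_i$ is covered by $Cr^{-n}$ balls of radius $r=\tau_i^{1/Q}$. Lemma \ref{l:thin} gives
\[
\F(S_i-T_i)\le C\,\eta_i^{1/(pQ(n+1))}.
\]
The right side is negligible, which contradicts \eqref{e:contra}.\qed

\subsection{Proof of Theorem \ref{t:main}}
Now $\Omega$ is closed, so $\E(S)=\M(S)-\M(\Sigma)$. Apply Theorem \ref{t:king} with $M=\M(\Sigma)+1$. There is $\delta\in(0,1)$ such that, if $\E(S)\le\delta$, the flat norm of $S-T$ is small enough for $S-T$ to be a boundary. Then $T\in\cC_\Sigma$, and \eqref{e:main} holds with $\gamma=\max\{2,1/\alpha\}$. If $\E(S)>\delta$, it holds for any $c\le\delta$.\qed

\section{Proof of Theorem \ref{t:exp}: The exponent}

\subsection{Hypersurfaces of projective space}
Normalize $\omega$ to be the Chern form of $\mathcal O(1)$. Put $d^c=\frac{\sqrt{-1}}{2\pi}(\db-\partial)$, so that $[P=0]=q\omega+dd^c\log|P|$ for a nonzero holomorphic section $P$ of $\mathcal O(q)$. By Lemma \ref{l:select}, it suffices to consider a nonzero cycle $S$ which satisfies \eqref{e:density} and has small deficit $E>0$. Let $q$ be its degree, and let $\cN_\rho$ be the $\rho$-neighbourhood of its support. Constants $C$ may depend on the mass bound.

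\emph{Step 1: an almost holomorphic section.} Regard $S$ as a closed current of degree two. By \eqref{e:tilt}, $S^{0,2}$ has mass at most $CE^{1/2}$. Let $\zeta=\db^*\mathsf G S^{0,2}$, where $\mathsf G$ is the Green operator of the $\db$-Laplacian, and let $A=\zeta+\bar\zeta$. Since $H^{0,2}(\CP^N)=0$, we have $\db\zeta=S^{0,2}$. The standard bounds on the Green kernel give
\[
\|\zeta\|_{L^1}\le CE^{1/2},\qquad|\zeta|\le CE^{1/2}\rho^{-n-1}\quad\text{outside }\cN_\rho .
\]
By the $\partial\db$-lemma,
\begin{equation}\label{e:hodge}
S=q\omega+dd^cu+dA
\end{equation}
for a real distribution $u$. We have $dA\wedge\Omega=0$, because $\db^*\zeta=0$. Also $S\wedge\Omega=\|S\|-e$, where $e\ge0$ is a measure on $\spt S$ of mass $E$. Taking the trace of \eqref{e:hodge}, we may therefore choose
\[
u(x)=-\int G(x,x')\,d(\|S\|-e)(x').
\]
Here $G$ is a multiple of the scalar Green function plus a constant. It is comparable to $\dist^{-n}$, and $|\nabla G|\le C\dist^{-n-1}$.

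Outside $\spt S$, both $u$ and $A$ are smooth. Multiply the norm of $\mathcal O(q)$ by $e^{-u}$, and subtract $2\pi\sqrt{-1}A$ from the resulting Chern connection. By \eqref{e:hodge}, this unitary connection is flat outside $\spt S$. Its holonomy is trivial: smoothing \eqref{e:hodge} and integrating over a $2$-chain bounded by a loop shows that the holonomy angle is $2\pi$ times the intersection number of the chain with $S$, up to sign. A parallel section of unit length is then a section $s$ of $\mathcal O(q)$ on $X\setminus\spt S$ with
\[
|s|=e^u,\qquad\db s=2\pi\sqrt{-1}\,\zeta s .
\]

\emph{Step 2: a weight.} Put $\rho=E^{1/(6N)}$ and let $\lambda\ge\rho$ be small. Let $u_\lambda$ be the average of the translates of $u$ under $SU(N+1)$, with respect to a mollifier at scale $\lambda$. This averaging commutes with $d$ and $d^c$, and preserves $\omega$, bidegrees and positivity. By \eqref{e:tilt}, $S^{1,1}$ differs from a positive current by one of mass at most $CE^{1/2}$. Hence, for small $E$,
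\begin{equation}\label{e:curv}
q\omega+dd^cu_\lambda\ge-CE^{1/2}\lambda^{-2N-1}\omega\ge-\omega .
\end{equation}
The averaged kernel differs from $\min\{G,\lambda^{-n}\}$ by at most $C\lambda(\lambda+\dist)^{-n-1}$. Using \eqref{e:density} and $E\rho^{-n}\le1$, we obtain
\[
u(x)-u_\lambda(x)=-\int\big(G(x,\cdot)-\lambda^{-n}\big)_+\,d\|S\|+O(1)\qquad(x\notin\cN_\rho).
\]
The integral is nonnegative, and it is bounded outside $\cN_\lambda$. It equals $\int_{\lambda^{-n}}^\infty\|S\|(\{G(x,\cdot)>\tau\})\,d\tau$. So, by the lower bound in \eqref{e:density}, it is at least $c_1\log(\lambda/\rho)-C$ on $\cN_{2\rho}$, where $c_1>0$ \emph{depends only on $N$}. Define $\lambda$ by $(\rho/\lambda)^{c_1}=\lambda^{N+1}$. It is a power of $E$ with exponent depending only on $N$. We have shown that $|s|e^{-u_\lambda}$ is at most $C$ outside $\cN_\rho$, at most $C\lambda^{N+1}$ on $\cN_{2\rho}\setminus\cN_\rho$, and at least $1/C$ outside $\cN_\lambda$.

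\emph{Step 3: correction.} Let $\chi$ be a cutoff equal to $0$ on $\cN_\rho$ and to $1$ outside $\cN_{2\rho}$, with $|\nabla\chi|\le C/\rho$. By \eqref{e:density}, $\cN_{2\rho}$ has volume at most $C\rho^2$. Therefore
\[
\int|\db(\chi s)|^2e^{-2u_\lambda}\le C\lambda^{2N+2}+CE\rho^{-2n-2}\le C\lambda^{2N+2}.
\]
The anticanonical bundle has Chern form $(N+1)\omega$. So \eqref{e:curv} and H\"ormander's estimate give a section $v$ with $\db v=\db(\chi s)$ and $\int|v|^2e^{-2u_\lambda}\le C\lambda^{2N+2}$. The section $P=\chi s-v$ is holomorphic.

Outside $\cN_\lambda$, the function $f=P/s-1$ has $L^2$ norm at most $C\lambda^{N+1}$ and satisfies $|\db f|\le C(1+|f|)$. Interior estimates on balls of radius $\lambda$ give $|f|\le C\lambda<1/2$ outside $\cN_{2\lambda}$. In particular $P\ne0$. Let $T=[P=0]$. Then
\[
S-T=d\eta,\qquad\eta=d^c(u-\log|P|)+A\in L^1 .
\]
Outside $\cN_{2\lambda}$ we have $2\pi\eta=d\arg(s/P)$, and the argument is single valued there. Subtract from $\eta$ the differential of a cutoff of $\arg(s/P)/2\pi$. This shows that $S-T$ bounds a normal current supported in $\cN_{3\lambda}$. By \eqref{e:density}, that set is covered by $C\lambda^{-n}$ balls of radius $\lambda$. Lemma \ref{l:thin} yields $\F(S-T)\le C\lambda^{1/(n+1)}$, which proves (i).\qed

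\subsection{Concurrent curves}
Take the $q$ lines $\{z_1^q+z_2^q=0\}$ in $\CP^2$. Blow up $q+1$ points on each of them, outside the closed unit ball of $\C^2$, and give the resulting surface any K\"ahler metric. Let $L_1,\dots,L_q$ be the strict transforms, and $\Sigma=\sum L_j$.

The normal bundle of $L_j$ has degree $-q$, so it has no nonzero holomorphic section. Jacobi fields of compact complex submanifolds are holomorphic normal sections \cite[\S3.5]{Ss}. Hence each $L_j$ is strictly stable. Since $\Sigma\cdot L_j=-1$, every $T\in\cC_\Sigma$ contains every $L_j$. Then $T-\Sigma$ is effective and null-homologous, so $T=\Sigma$.

Let $\chi$ be a cutoff supported in the unit ball and equal to $1$ on $B_{1/2}$. For small $t>0$, define $S_t$ by replacing $\Sigma$ in the unit ball with $\{z_1^q+z_2^q=t^q\chi\}$. This cycle is homologous to $\Sigma$ and converges to it as $t\to0$. It is holomorphic in $B_{1/2}$. Elsewhere it is a graph over $\Sigma$ of $C^1$ norm $O(t^q)$. Thus
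\[
\M(S_t)-\M(\Sigma)=\E(S_t)\le Ct^{2q}.
\]
The point $(t,0)$ lies on $S_t$, at distance at least $ct$ from $\Sigma$. Let $\vartheta_t\ge0$ be a standard bump function on the ball of radius $ct/2$ about it, and put $\phi=t\vartheta_t\omega$. Then $|\phi|+|d\phi|\le C$, while $(S_t-\Sigma)(\phi)\ge c't^3$. So $\F(S_t-\Sigma)\ge c''t^3$, and \eqref{e:main} forces $3\gamma\ge2q$. This proves (ii).\qed

\subsection{Final remarks}
Theorem \ref{t:main} also controls minimizers of nearby functionals. Let $F$ be any parametric functional with $|F(S)-\M(S)|\le\eta\,\M(S)$ for all $S$, for example the area of a $C^0$-close metric. If $\eta\le1/2$, an $F$-minimizer homologous to $\Sigma$ has deficit at most $4\eta\M(\Sigma)$. It therefore lies within flat distance $C\eta^{1/\gamma}$ of $\cC_\Sigma$.

The exponent in Theorem \ref{t:main} is not explicit, and we do not claim that the one in Theorem \ref{t:exp}(i) is optimal. Our proof uses the holomorphic equations of Section 3 in an essential way. It leaves open whether \eqref{e:main} holds for general singular mass minimizers in real analytic metrics, with $\cC_\Sigma$ replaced by the set of minimizers.

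\end{document}
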